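\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[colorlinks,linktocpage]{hyperref}
\hypersetup{citecolor=blue,linkcolor=blue}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem*{rem*}{Remark}

\newcommand{\kk}{\mathbf{k}}
\newcommand{\gin}{\operatorname{gin}}
\newcommand{\chr}{\operatorname{char}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\ini}{\operatorname{in}}
\numberwithin{equation}{section}

\begin{document}
\title[On the comparison of algebraic shiftings]{On the comparison of symmetric and exterior algebraic shifting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A simplicial complex $\Delta$ has a symmetric algebraic shifting $\Delta^s$ and an exterior algebraic shifting $\Delta^e$. Aramova, Herzog and Hibi conjectured that the graded Betti numbers of $I_{\Delta^s}$ never exceed those of $I_{\Delta^e}$. Using a characteristic $2$ argument in the spirit of generic anisotropy, we prove this inequality on the linear strand when $\Delta^e$ is formed in characteristic $2$. The same argument proves the conjecture of Pilaud and Santos that every $k$-triangulation of a polygon is generically minimally rigid in dimension $2k$. We then show that the inequality fails on the next strand, whatever field is used to form $\Delta^e$. Hence the Aramova--Herzog--Hibi conjecture is false, already for a flag complex with $24$ vertices. We also show that symmetric shifting does not commute with Alexander duality.
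\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
The subject of this paper is the relation between the two versions of Kalai's algebraic shifting \cite{Kal02}. Each version replaces a simplicial complex $\Delta$ by a shifted complex with the same face numbers and the same homology. The symmetric shifting $\Delta^s$ comes from a generic change of coordinates in the face ring, and the exterior shifting $\Delta^e$ from a generic change of coordinates in the exterior face ring. For graphs, the first records generic rigidity and the second records hyperconnectivity \cite{Kal85,Lee96}. The two complexes are different in general, for instance when $\Delta=K_{3,3}$.

Aramova, Herzog and Hibi \cite{AHH00} studied the effect of shifting on the graded Betti numbers of Stanley--Reisner ideals. In characteristic $0$ they proved $\beta_{ij}(I_\Delta)\leq\beta_{ij}(I_{\Delta^s})$, and they conjectured
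\[\beta_{ij}(I_{\Delta^s})\leq\beta_{ij}(I_{\Delta^e})\quad\text{for all }i,j.\]
Murai and Hibi \cite{MH09} later bounded the Betti numbers of both $I_\Delta$ and $I_{\Delta^e}$ by those of any combinatorial shifting. To our knowledge the comparison of $\Delta^s$ with $\Delta^e$ has remained open.

The comparison is also of interest in rigidity theory. Pilaud and Santos \cite{PS09} conjectured that every $k$-triangulation of a convex polygon is generically minimally rigid in $\mathbb R^{2k}$, and proved this for $k=2$. Crespo Ruiz and Santos \cite{CRS24} proved the exterior analogue for all $k$, namely that $k$-triangulations are bases of the generic hyperconnectivity matroid. What was missing is a way to pass from the exterior statement to the symmetric one.

We obtain such a passage in the spirit of the method of generic anisotropy, introduced by Papadakis and Petrotou \cite{PP20} and studied further by Fan \cite{Fan21}. Two ideas in our proof have analogues in \cite{Fan21}. The first is that a statement about generic linear forms may be checked after the parameters have been specialized to suit the problem (compare \cite[Lemma 3.1]{Fan21}). The second is that, in characteristic $2$, cross terms cancel and a mixed partial derivative in the parameters isolates the contribution of squares \cite[Theorem 4.1]{Fan21}. In these papers the method shows that squares do not vanish in the face ring of a sphere. We apply a similar argument to a determinant, and find that in any graded algebra of characteristic $2$ a generic linear form has rank at least the dimension of the span of the squares. This compares the two shiftings, because in characteristic $2$ the exterior face ring is the face ring modulo squares.

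The paper is arranged as follows. Section \ref{sec:prelim} fixes notation and expresses the Betti numbers of both shiftings in terms of generic linear sections. In Section \ref{sec:squares} we prove the inequality for squares (Lemma \ref{lem:squares}) and deduce the conjectured comparison on the linear strand, with $\Delta^e$ formed in characteristic $2$ (Theorem \ref{thm:degree2} and Corollary \ref{cor:strand}). Section \ref{sec:multi} uses this to prove the Pilaud--Santos conjecture for all $k$ (Theorem \ref{thm:PS}). In Section \ref{sec:counter} we show that the comparison breaks down in the next degree, which disproves the Aramova--Herzog--Hibi conjecture (Theorem \ref{thm:counter}). The counterexample is the join of two necklaces of six triangles. Its verification uses specialization but no squares. In Section \ref{sec:dual} we show that symmetric shifting does not commute with Alexander duality (Theorem \ref{thm:dual}).

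\section{Preliminaries}\label{sec:prelim}
\subsection{Face rings and generic linear forms}\label{subsec:generic}
All fields are infinite. Let $\Delta$ be a simplicial complex with vertex set $[n]=\{1,\dots,n\}$, and let $f_{i}$ be its number of $i$-dimensional faces, with $f_{-1}=1$. Let $S=\kk[x_1,\dots,x_n]$, and let $E$ be the exterior algebra on $x_1,\dots,x_n$. The monomials of the nonfaces of $\Delta$ generate ideals $I_\Delta\subset S$ and $J_\Delta\subset E$. The \emph{face ring} and the \emph{exterior face ring} of $\Delta$ are
\[\kk[\Delta]=S/I_\Delta,\qquad \kk\{\Delta\}=E/J_\Delta.\]

For $j\geq1$, $d\geq0$ and generic linear forms $\theta_1,\theta_2,\dots$, put
\begin{align*}
a(j,d)&=\dim_\kk\big(\kk[\Delta]/(\theta_1,\dots,\theta_{d+j-1})\big)_j,\\
b(j,d)&=\dim_\kk\big(\kk\{\Delta\}/(\theta_1,\dots,\theta_{d})\big)_j.
\end{align*}
These numbers are coranks of matrices whose entries are integer polynomials in the coefficients of the forms. So they depend only on $\Delta$ and $p=\chr\kk$, and we write $a_p$, $b_p$ when $p$ matters. A minor that is nonzero after substituting values, or after reduction modulo $p$, is a nonzero polynomial. This gives the \emph{specialization principle}: a generic corank is at most the corank for any particular choice of the parameters, and the generic corank in characteristic $0$ is at most the one in characteristic $p$.

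\subsection{Algebraic shifting}
We follow the conventions of \cite[Chapter 11]{HH11}. Generic initial ideals are taken in the reverse lexicographic order with $x_1>\dots>x_n$. For a monomial $u$, let $m(u)$ be the largest index of a variable dividing it.

The \emph{exterior shifting} $\Delta^e$ is defined, over any infinite field, by $J_{\Delta^e}=\gin(J_\Delta)$. The \emph{symmetric shifting} $\Delta^s$ is always formed in characteristic $0$. For $u=x_{i_1}\cdots x_{i_j}$ with $i_1\leq\dots\leq i_j$, put
\[u^\sigma=x_{i_1}x_{i_2+1}\cdots x_{i_j+j-1}.\]
By \cite{AHH00}, the monomials $u^\sigma$, where $u$ runs over the minimal generators of $\gin(I_\Delta)$, lie in $S$ and minimally generate a squarefree strongly stable ideal. This ideal is $I_{\Delta^s}$.

\begin{conj}[Aramova--Herzog--Hibi \cite{AHH00}]\label{conj:AHH}
In characteristic $0$, every simplicial complex $\Delta$ satisfies $\beta_{ij}(I_{\Delta^s})\leq\beta_{ij}(I_{\Delta^e})$ for all $i,j$.
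\end{conj}

We need three standard facts, for which see \cite{HH11}. First, $\gin(I_\Delta)$ (in characteristic $0$) and $\gin(J_\Delta)$ are strongly stable. Second, taking reverse lexicographic initial ideals commutes with setting the last variables equal to zero. Third, a squarefree strongly stable ideal $I$ has Betti numbers
\begin{equation}\label{eq:EK}
\beta_{i,i+j}(I)=\sum_u\binom{m(u)-j}{i},
\end{equation}
where $u$ runs over the minimal generators of degree $j$ \cite{AHH98}. They give the following form of a known formula.

\begin{lem}\label{lem:betti}
Let $(\Gamma,c)$ be either $(\Delta^s,a_0)$ or $(\Delta^e,b)$. Then for $j\geq2$,
\[\beta_{i,i+j}(I_\Gamma)=\sum_{d=0}^{n-j}\big(c(j-1,d+1)-c(j,d)+c(j,d+1)\big)\binom{n-d-j}{i}.\]
\end{lem}
\begin{proof}
By \eqref{eq:EK}, it suffices to show that the expression in parentheses counts the minimal generators of $I_\Gamma$ of degree $j$ and largest index $n-d$. Call a monomial \emph{standard} if it is not in the generic initial ideal under consideration. Let $h(j,\mu)$ be the number of standard monomials of degree $j$ in $x_1,\dots,x_\mu$. By strong stability, a monomial $u$ with $m(u)=\mu$ is standard or a minimal generator if and only if $u/x_\mu$ is standard.

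In the symmetric case take $\mu=n-d-j+1$. The number of minimal generators $u$ of degree $j$ with $m(u)=\mu$ is
\[h(j-1,\mu)-\big(h(j,\mu)-h(j,\mu-1)\big),\]
and these are the generators with $m(u^\sigma)=n-d$. By the second fact, the three terms are $a_0(j-1,d+1)$, $a_0(j,d)$ and $a_0(j,d+1)$.

In the exterior case take $\mu=n-d$. The count is
\[h(j-1,\mu-1)-\big(h(j,\mu)-h(j,\mu-1)\big),\]
and the three terms are $b(j-1,d+1)$, $b(j,d)$ and $b(j,d+1)$.
\end{proof}

\subsection{Stresses}\label{subsec:stress}
Let $G$ be a graph. A \emph{weighting} of $G$ assigns a scalar $\omega_{uv}=\omega_{vu}$ to each edge $uv$. Given nonzero vectors $\lambda_v\in\kk^{d+1}$, a weighting is a \emph{stress} if
\begin{equation}\label{eq:stress}
\sum_{u:\,uv\in G}\omega_{uv}\,\lambda_u\wedge\lambda_v=0\quad\text{for every vertex }v.
\end{equation}
Let $s_d(G)$ be the dimension of the space of stresses for generic $\lambda_v$. Rescaling a vector does not change this dimension. For $\lambda_v=(1,p_v)$, equation \eqref{eq:stress} is the equilibrium condition $\sum_u\omega_{uv}(p_u-p_v)=0$. Thus a graph with $n\geq d+1$ vertices is \emph{generically minimally rigid} in $\mathbb R^d$ exactly when it has $dn-\binom{d+1}{2}$ edges and $s_d(G)=0$ in characteristic $0$.

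Suppose that $G$ is the graph of $\Delta$, and let $\lambda_v$ list the coefficients of $x_v$ in $\theta_1,\dots,\theta_{d+1}$. A linear functional on $(\kk[\Delta]/(\theta_1,\dots,\theta_{d+1}))_2$ is a symmetric matrix $(\omega_{uv})$, supported on the edges and the diagonal, with $\sum_u\omega_{uv}\lambda_u=0$ for all $v$. Its off-diagonal part is a stress, and each stress extends uniquely to such a matrix. Hence, as in \cite{Lee96},
\begin{equation}\label{eq:lee}
a(2,d)=s_d(G).
\end{equation}

Given vectors $\lambda_v\in\kk^3$, a weighting is a \emph{cofactor stress} if
\begin{equation}\label{eq:cofactor}
\sum_{u:\,uv\in G}\omega_{uv}\,f(\lambda_u\times\lambda_v)=0
\end{equation}
for every vertex $v$ and every ternary cubic form $f$. Let $t(G)$ be the dimension of the space of cofactor stresses for generic $\lambda_v$. These are the dependencies of the $C^2_3$-cofactor matroid of spline theory \cite{Whi96}. The specialization principle applies to $s_d(G)$ and $t(G)$.

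\subsection{Koszul and Cartan complexes}\label{subsec:koszul}
A sequence of $r$ linear forms is the same as a linear map
\[U\to\kk x_1\oplus\dots\oplus\kk x_n,\qquad y\mapsto\sum_v\lambda_v(y)x_v,\]
where $U=\kk^r$ and $\lambda_v\in U^*$. Let $D^qU$ be the $q$-th divided power of $U$, that is, the dual of the space of forms of degree $q$ on $U$. The \emph{Koszul complex} of a graded $S$-module $M$ has terms $\bigwedge^qU\otimes M$. The \emph{Cartan complex} of a graded $E$-module $M$ has terms $D^qU\otimes M$. In both, the differential is $\sum_v\iota_v\otimes x_v$, where $\iota_v$ is contraction with $\lambda_v$.

To treat the two cases together, we fix $j\geq1$ and $d\geq0$ and take generic forms, with $r=d+j-1$ in the symmetric case and $r=d$ in the exterior case. Let $H_q(M;j,d)$ be the $q$-th homology of the degree $j$ strand, whose $q$-th term involves $M_{j-q}$. Then $H_0(\kk[\Delta];j,d)$ has dimension $a(j,d)$, and $H_0(\kk\{\Delta\};j,d)$ has dimension $b(j,d)$.

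The strands of $\kk[\Delta]$ and $\kk\{\Delta\}$ have the same Euler characteristic,
\[\chi(j,d)=\sum_{i=0}^j(-1)^{j-i}\binom{d+j-i-1}{j-i}f_{i-1}.\]
For the Cartan complex this is a count of its terms. For the Koszul complex it follows from the Hilbert series $\sum_i f_{i-1}z^i/(1-z)^i$ of $\kk[\Delta]$. Since $\chi(j,d)$ is the coefficient of $z^j$ in $(1+z)^{-d}\sum_if_{i-1}z^i$, we have
\begin{equation}\label{eq:pascal}
\chi(j-1,d+1)-\chi(j,d)+\chi(j,d+1)=0.
\end{equation}

For $W\subset[n]$, let $M_W$ be the quotient of $S$ (resp.\ $E$) by the variables not in $W$, and put $U_W=\bigcap_{v\in W}\ker\lambda_v$.

\begin{lem}\label{lem:simplex}
We have $H_q(M_W;j,d)=0$ for $q\neq0,j$. The group $H_j(M_W;j,d)$ is the subspace $\bigwedge^jU_W$ of $\bigwedge^jU$ (resp.\ the subspace $D^jU_W$ of $D^jU$). It vanishes if $|W|\geq d$.
\end{lem}
\begin{proof}
The map $U\to\bigoplus_{v\in W}\kk x_v$ has maximal rank and kernel $U_W$. If it is injective, the forms are part of a system of variables for $M_W$, so there is no homology in positive homological degree. If it is surjective, choose a complement of $U_W$ in $U$. The complex becomes the tensor product of the Koszul (resp.\ Cartan) resolution of $\kk$ with $\bigwedge U_W$ (resp.\ $DU_W$), the latter with zero differential. Finally, if $|W|\geq d$, then $\dim U_W\leq j-1$ in the symmetric case and $U_W=0$ in the exterior case.
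\end{proof}

\section{Squares and generic linear forms}\label{sec:squares}
In this section $\kk$ has characteristic $2$.

In \cite{PP20,Fan21} the Lefschetz property is derived from the nonvanishing of squares. The next lemma is a quantitative statement of the same kind in degree one. It needs neither Poincar\'e duality nor the nonvanishing of all squares.

\begin{lem}\label{lem:squares}
Let $A$ be a commutative graded $\kk$-algebra with $\dim A_1<\infty$, and let $Q\subset A_2$ be the span of the squares of the elements of $A_1$. Then $\dim\ell A_1\geq\dim Q$ for generic $\ell\in A_1$.
\end{lem}
\begin{proof}
Choose $u_1,\dots,u_s\in A_1$ whose squares form a basis of $Q$. Choose linear functions $\Psi_1,\dots,\Psi_s$ on $A_2$ with $\Psi_i(u_j^2)=\delta_{ij}$. We specialize $\ell$ to $c_1u_1+\dots+c_su_s$ and consider the polynomial
\[F(c_1,\dots,c_s)=\det\big(\Psi_i(\ell u_j)\big)_{1\leq i,j\leq s}.\]
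Signs play no role in characteristic $2$, so
\[\frac{\partial^sF}{\partial c_1\cdots\partial c_s}=\sum_{\pi,\rho}\ \prod_{i=1}^s\Psi_i\big(u_{\pi(i)}u_{\rho(i)}\big),\]
where $\pi$ and $\rho$ run over all permutations of $[s]$. The terms indexed by $(\pi,\rho)$ and $(\rho,\pi)$ are equal, so they cancel when $\pi\neq\rho$. What remains is
\[\sum_\pi\prod_{i=1}^s\Psi_i\big(u_{\pi(i)}^2\big)=1.\]
Thus $F\neq0$, and $\ell u_1,\dots,\ell u_s$ are linearly independent for some $\ell$. The rank of multiplication by a generic $\ell$ is at least as large.
\end{proof}

\begin{thm}\label{thm:degree2}
For every simplicial complex $\Delta$ and every $d\geq0$,
\[a_0(2,d)\leq a_2(2,d)\leq b_2(2,d).\]
\end{thm}
\begin{proof}
The first inequality is the specialization principle. For the second, let $A=\kk[\Delta]/(\theta_1,\dots,\theta_d)$ with generic $\theta_i$. Squaring is additive, so $Q$ is spanned by $x_1^2,\dots,x_n^2$. Moreover $E=S/(x_1^2,\dots,x_n^2)$ in characteristic $2$. Hence
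\[A_2/Q=\big(\kk\{\Delta\}/(\theta_1,\dots,\theta_d)\big)_2.\]
By Lemma \ref{lem:squares}, for generic $\ell$ we get
\[a_2(2,d)\leq\dim A_2/\ell A_1\leq\dim A_2/Q=b_2(2,d).\qedhere\]
\end{proof}

The number $b(2,d)$ is the nullity of the graph of $\Delta$ in the $d$-hyperconnectivity matroid of \cite{Kal85}. So by \eqref{eq:lee}, a graph that is independent in this matroid in characteristic $2$ is independent in the generic rigidity matroid of $\mathbb R^d$. For Betti numbers we obtain the following.

\begin{cor}\label{cor:strand}
If $\Delta^e$ is formed in characteristic $2$, then
\[\beta_{i,i+2}(I_{\Delta^s})\leq\beta_{i,i+2}(I_{\Delta^e})\quad\text{for all }i.\]
\end{cor}
\begin{proof}
Apply Lemma \ref{lem:betti} with $j=2$. For both $c=a_0$ and $c=b_2$ we have $c(1,d)=n-d$, $c(2,0)=f_1$ and $c(2,n-1)=0$. Here $a_0(2,0)=f_1$ holds because $\dim\kk[\Delta]_2=n+f_1$ and multiplication by $x_1+\dots+x_n$ is injective. For $1\leq d\leq n-2$, the coefficient of $c(2,d)$ in the formula is $\binom{n-d-1}{i}-\binom{n-d-2}{i}\geq0$. Now use Theorem \ref{thm:degree2}.
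\end{proof}

\section{A proof of the Pilaud--Santos conjecture}\label{sec:multi}
In this section $\kk$ is algebraically closed of characteristic $2$.

Place the vertices $1,\dots,n$ in this order on a circle, where $n\geq2k+1$. A \emph{$(k+1)$-crossing} is a set of $k+1$ chords, any two of which cross in their interiors. A \emph{$k$-triangulation} is a maximal graph on $[n]$ without a $(k+1)$-crossing. Every $k$-triangulation has
\begin{equation}\label{eq:edges}
2kn-\binom{2k+1}{2}=\binom n2-\binom{n-2k}{2}
\end{equation}
edges \cite{Nak00,DKM02}.

\begin{thm}\label{thm:PS}
Every $k$-triangulation is generically minimally rigid in $\mathbb R^{2k}$.
\end{thm}

By Theorem \ref{thm:degree2}, it is enough to prove the exterior statement in characteristic $2$. Like the argument of Crespo Ruiz and Santos \cite{CRS24}, ours rests on a Gr\"obner basis of Pfaffians. Algebraic independence does not imply the nonvanishing of a Jacobian in characteristic $2$, so we check the Jacobian directly.

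Let $z_g$, for $g\in\binom{[n]}2$, be the entries of a generic alternating $n\times n$ matrix. Let $I$ be the ideal generated by its principal Pfaffians of size $2k+2$.

\begin{thm}[Jonsson--Welker \cite{JW07}]\label{thm:JW}
There is a monomial order for which $\ini(I)$ is generated by the monomials $z^C=\prod_{g\in C}z_g$, where $C$ runs over the $(k+1)$-crossings.
\end{thm}

Any $2k+2$ vertices carry exactly one $(k+1)$-crossing $C$, so the Pfaffian on these vertices has leading monomial $z^C$. Thus the Pfaffians form a Gr\"obner basis. Their coefficients are $\pm1$, so by Buchberger's criterion the theorem in characteristic $0$ implies the theorem over every field.

\begin{proof}[Proof of Theorem \ref{thm:PS}]
Let $T$ be a $k$-triangulation, regarded as a $1$-dimensional complex, and let $N=\binom{[n]}2\setminus T$. By maximality, for each $f\in N$ there is a $(k+1)$-crossing $C_f$ with $f\in C_f\subset T\cup\{f\}$. Let $P_f$ be the Pfaffian with leading monomial $z^{C_f}$, and put
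\[R=\det\big(\partial P_f/\partial z_g\big)_{f,g\in N}.\]

The polynomial $z_g\,\partial P_f/\partial z_g$ is the sum of the terms of $P_f$ divisible by $z_g$. For $g\in N$, it contains the leading term of $P_f$ if and only if $g=f$. Hence the leading monomial of $R\prod_{g\in N}z_g$ comes from the diagonal alone, and equals $\prod_{f\in N}z^{C_f}$. It follows that
\[\ini(R)=\prod_{f\in N}z^{C_f\setminus\{f\}}.\]
This monomial involves only edges of $T$. So it is not in $\ini(I)$, and $R\notin I$.

The ideal $I$ is radical, since $\ini(I)$ is squarefree. Its zero set consists of the alternating matrices of rank at most $2k$. Identifying alternating matrices with $E_2$, these are the elements
\[\xi=\theta_1\theta_2+\theta_3\theta_4+\dots+\theta_{2k-1}\theta_{2k},\qquad\theta_i\in E_1.\]
We can therefore choose linearly independent $\theta_1,\dots,\theta_{2k}$ with $R(\xi)\neq0$.

Let $L\subset E_2$ be the degree $2$ part of the ideal $(\theta_1,\dots,\theta_{2k})$. Every $\eta\in L$ is the derivative of $\xi$ along some variation of the $\theta_i$, and $P_f(\xi)$ vanishes identically in the $\theta_i$. Therefore
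\[\sum_g\frac{\partial P_f}{\partial z_g}(\xi)\,\eta_g=0\quad\text{for all }f\in N,\]
where $\eta_g$ are the coordinates of $\eta$. If $\eta$ is supported on $N$, then $R(\xi)\neq0$ forces $\eta=0$. Hence $L$ injects into $\kk\{T\}_2$. Both spaces have dimension \eqref{eq:edges}, so $L$ maps onto $\kk\{T\}_2$.

By specialization, $b_2(2,2k)=0$ for $T$. Theorem \ref{thm:degree2} and \eqref{eq:lee} give $s_{2k}(T)=0$ in characteristic $0$. Together with the edge count \eqref{eq:edges}, this proves the theorem.
\end{proof}

\section{A counterexample to Conjecture \ref{conj:AHH}}\label{sec:counter}
In this section $\Delta^e$ may be formed in any characteristic.

In view of Corollary \ref{cor:strand}, one may ask whether the comparison continues to hold for generators of degree $3$. It does not. Let $L$ be the complex obtained from a hexagon by attaching a triangle, with a new vertex, along each of its six edges.

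\begin{thm}\label{thm:counter}
The join $\Delta=L*L$ is a flag complex with $24$ vertices, and
\[\beta_{19,22}(I_{\Delta^s})\geq1,\qquad\beta_{19,22}(I_{\Delta^e})=0.\]
Moreover, for every $m$ there is a complex $\Delta$, on some number $n$ of vertices, with $\beta_{n-5,n-2}(I_{\Delta^s})\geq m$ and $\beta_{n-5,n-2}(I_{\Delta^e})=0$.
\end{thm}

The proof turns any graph into a complex whose symmetric shifting detects the stresses of the graph, and whose exterior shifting detects its cofactor stresses.

Let $X$ be a triangulation of the $3$-sphere, and let $G$ be a spanning subgraph of its graph. For each edge $g$ of $X$ that is not in $G$, introduce a new vertex $w_g$. For a face $\tau\in X$, including $\tau=\emptyset$, put
\[W(\tau)=\tau\cup\{w_g: g\subset\tau,\ g\notin G\}.\]
Let $\Delta(X,G)$ consist of all subsets of the sets $W(\tau)$. Note that $|W(\tau)|\leq2$ if and only if $\tau$ is empty, a vertex, or an edge of $G$.

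\begin{prop}\label{prop:transfer}
Let $\Delta=\Delta(X,G)$ have $n$ vertices. Then
\[\beta_{n-5,n-2}(I_{\Delta^s})=s_4(G),\qquad\beta_{n-5,n-2}(I_{\Delta^e})=t(G),\]
where each right-hand side is computed over the field used for the shifting.
\end{prop}
\begin{proof}
We treat both cases at once. Let $M$ be $\kk[\Delta]$ or $\kk\{\Delta\}$, and let $c$ be $a$ or $b$ accordingly. We resolve $M$ by the rings of simplices, in the manner of the complexes used for splines in \cite{Bil88} and for face rings in \cite{AY21}.

Orient the faces of $X$, with the facets oriented coherently, and put
\[P^i=\bigoplus_{\tau\in X,\ |\tau|=4-i}M_{W(\tau)}\qquad(0\leq i\leq4).\]
The quotient maps, multiplied by the incidence signs of $X$, give a complex
\begin{equation}\label{eq:resolution}
0\to M\to P^0\to P^1\to P^2\to P^3\to P^4\to0.
\end{equation}
We claim that it is exact. Consider a monomial with support $F$. Let $\overline F$ be the set of vertices of $X$ obtained from $F$ by replacing each $w_g$ with the two ends of $g$. Then $F\subset W(\tau)$ if and only if $\overline F\subset\tau$. If $F\notin\Delta$, the complex \eqref{eq:resolution} vanishes in the multidegree of the monomial. Otherwise $\overline F\in X$, and in this multidegree $P^\bullet$ is the augmented chain complex of the sphere $\lk_{\overline F}X$. Its only homology is the fundamental class, which is the image of the monomial of $M$. This proves the claim.

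Fix $j\in\{2,3\}$ and $d\leq3$. Applying the Koszul or Cartan complex to \eqref{eq:resolution} gives a spectral sequence
\[E_1^{i,q}=H_q(P^i;j,d)\ \Longrightarrow\ H_{q-i}(M;j,d),\]
whose $r$-th differential goes from position $(i,q)$ to $(i+r,q+r-1)$. By Lemma \ref{lem:simplex}, only the rows $q=0$ and $q=j$ can be nonzero. The row $q=0$ does not contribute to homology of positive degree. In the row $q=j$ only faces with $|W(\tau)|\leq d-1$ occur, so $i\geq5-d$ and $q-i\leq j+d-5$. Consequently
\begin{equation}\label{eq:regular}
c(j,d)=\chi(j,d)\quad\text{if }j+d\leq5.
\end{equation}

Now let $j=d=3$. The same bound gives $H_q(M;3,3)=0$ for $q\geq2$, and the only term contributing to $H_1$ is $E^{2,3}$. No differential enters this position, since $E_1^{1,3}=0$ and the rows $q=1,2$ vanish. Only the first differential can leave it. Hence $H_1(M;3,3)$ is the kernel of $E_1^{2,3}\to E_1^{3,3}$. By Lemma \ref{lem:simplex}, this map is
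\[\bigoplus_{uv\in G}{\textstyle\bigwedge^3}U_{\{u,v\}}\to\bigoplus_v{\textstyle\bigwedge^3}U_{\{v\}}
\qquad\text{or}\qquad
\bigoplus_{uv\in G}D^3U_{\{u,v\}}\to\bigoplus_vD^3U_{\{v\}},\]
and its components are inclusions multiplied by incidence signs.

In the symmetric case $\dim U=5$. Under $\bigwedge^3U\cong\bigwedge^2U^*$, the line $\bigwedge^3U_{\{u,v\}}$ is spanned by $\lambda_u\wedge\lambda_v$. In the exterior case $\dim U=3$. The line $U_{\{u,v\}}$ is spanned by $\lambda_u\times\lambda_v$, and $D^3U_{\{u,v\}}$ is spanned by the evaluation of cubic forms at this vector. Both generators change sign when $u$ and $v$ are interchanged, as the incidence signs do. So the kernel is defined by \eqref{eq:stress} in the first case and by \eqref{eq:cofactor} in the second. Writing $\kappa$ for $s_4(G)$ or $t(G)$, we obtain
\begin{equation}\label{eq:defect}
c(3,3)=\chi(3,3)+\kappa.
\end{equation}

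Finally, apply Lemma \ref{lem:betti} with $j=3$ and $i=n-5$. The binomial coefficient $\binom{n-d-3}{n-5}$ vanishes for $d\geq3$ and equals $1$ for $d=2$. By \eqref{eq:pascal} and \eqref{eq:regular}, the terms with $d=0$ and $d=1$ are zero. By \eqref{eq:pascal}, \eqref{eq:regular} and \eqref{eq:defect}, the term with $d=2$ is $\kappa$.
\end{proof}

It remains to find a graph that separates the two kinds of stress. The graph $K_{6,6}$ is known to do so: its stress in $\mathbb R^4$ comes from the work of Bolker and Roth \cite{BR80}, and its independence in the cofactor matroid was observed by Whiteley \cite{Whi96}. We include a proof that works over every infinite field.

\begin{lem}\label{lem:K66}
We have $s_4(K_{6,6})\geq1$ and $t(K_{6,6})=0$.
\end{lem}
\begin{proof}
Let $u_1,\dots,u_6$ and $v_1,\dots,v_6$ be the two vertex classes. Six vectors in $\kk^5$ are dependent, so there are nontrivial relations $\sum_i\alpha_i\lambda_{u_i}=0$ and $\sum_j\gamma_j\lambda_{v_j}=0$. Then $\omega_{u_iv_j}=\alpha_i\gamma_j$ is a nonzero stress.

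For the second assertion it suffices to find one configuration with no cofactor stress. We regard the $\lambda_v$ as points of the projective plane and identify each vertex with its point. Take a triangle $v_1v_2v_3$. Put $v_4$ and $u_1$ on the line $v_1v_2$, put $v_5$ and $u_2$ on the line $v_1v_3$, and put $u_3$ on the line $v_2v_3$. Choose the twelve points to be distinct, with no collinear triples other than those this forces.

Let $\omega$ be a cofactor stress, and call an edge \emph{active} until we have shown that $\omega$ vanishes on it. The vector $\lambda_u\times\lambda_v$ represents the line $uv$. Given four pairwise nonproportional vectors, some cubic form vanishes at three of them and not at the fourth. So \eqref{eq:cofactor} gives the following rule: \emph{if the active edges at a vertex lie on at most four lines, then $\omega$ vanishes on each of them that is alone on its line.} We apply the rule repeatedly.
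\begin{enumerate}[(1)]
\item At $u_1$, the edges to $v_1,v_2,v_4$ share a line. So $\omega$ vanishes on $u_1v_3$, $u_1v_5$, $u_1v_6$.
\item At $u_2$, the edges to $v_1,v_3,v_5$ share a line. So $\omega$ vanishes on $u_2v_2$, $u_2v_4$, $u_2v_6$.
\item At $v_6$, four active edges remain, on distinct lines. So $\omega$ vanishes on all of them.
\item At $u_3$, five active edges remain, and those to $v_2,v_3$ share a line. So $\omega$ vanishes on $u_3v_1$, $u_3v_4$, $u_3v_5$.
\item At each of $v_4$ and $v_5$, four active edges remain, on distinct lines. So $\omega$ vanishes on all of them.
\item At each of $u_4,u_5,u_6$, three active edges remain, on distinct lines. So $\omega$ vanishes on all of them.
\end{enumerate}
The active edges now form the hexagon $v_1u_1v_2u_3v_3u_2$. At each of $v_1,v_2,v_3$ its two edges lie on different sides of the triangle, so the rule gives $\omega=0$.
\end{proof}

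\begin{proof}[Proof of Theorem \ref{thm:counter}]
Let $X$ be the join of two hexagons, and let $G=K_{6,6}$ consist of the edges between them. Then $\Delta(X,G)=L*L$, which has $24$ vertices. It is flag because $L$ is flag. The first assertion follows from Proposition \ref{prop:transfer} and Lemma \ref{lem:K66}.

For the second, let $X$ be the boundary of the cyclic $4$-polytope with $12m$ vertices. Its graph is complete, so we may take for $G$ a disjoint union of $m$ copies of $K_{6,6}$. Then $s_4(G)\geq m$ and $t(G)=0$.
\end{proof}

\begin{rem*}
By Lemma \ref{lem:betti}, the numbers $\beta_{i,i+3}$ of both shiftings depend only on the faces with at most three vertices. So the $2$-skeleton of $L*L$ is also a counterexample. Our arguments do not decide whether Corollary \ref{cor:strand} holds with $\Delta^e$ formed in characteristic $0$; see \cite{CRS23} for the corresponding question on matroids. Nor do they decide the weaker conjectured inequality $\beta_{ij}(I_\Delta)\leq\beta_{ij}(I_{\Delta^e})$.
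\end{rem*}

\section{Symmetric shifting and Alexander duality}\label{sec:dual}
In this section $\kk$ has characteristic $0$.

The \emph{Alexander dual} of $\Delta$ is $\Delta^\vee=\{F\subset[n]:[n]\setminus F\notin\Delta\}$. Exterior shifting commutes with this operation (see \cite{HT99,Kal02}). As far as we know, the corresponding question for symmetric shifting has not been answered. Lemma \ref{lem:K66} answers it too.

\begin{thm}\label{thm:dual}
For the graph $G=K_{6,6}$, regarded as a complex on $[12]$, we have $(G^\vee)^s\neq(G^s)^\vee$.
\end{thm}
\begin{proof}
The map $u\mapsto u^\sigma$ is a bijection from the quadratic monomials in $x_1,\dots,x_7$ to the $2$-subsets of $[8]$. So the number of edges of $G^s$ inside $[8]$ is $a(2,4)=s_4(G)$, which is positive by Lemma \ref{lem:K66}. Let $\{p,q\}$, with $p<q\leq8$, be such an edge. Its complement is a nonface of $(G^s)^\vee$.

Suppose that $(G^\vee)^s=(G^s)^\vee$. The ideal $I_{G^\vee}$ is generated in degree $10$ by the monomials of the complements of the edges of $G$. So the monomial of $[12]\setminus\{p,q\}$ is $u^\sigma$ for some $u\in\gin(I_{G^\vee})$ of degree $10$, and necessarily
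\[u=x_1^{p-1}x_2^{q-p-1}x_3^{12-q}.\]
After a generic change of coordinates, take an element of $I_{G^\vee}$ with leading monomial $u$, and set $x_4=\dots=x_{12}=0$. The result is a nonzero ternary form
\[\Phi=\sum_{g\in G}\omega_g\prod_{w\notin g}\lambda_w,\]
where $\lambda_1,\dots,\lambda_{12}$ are generic linear forms in $x_1,x_2,x_3$. Its leading monomial is still $u$. The order is reverse lexicographic and $12-q\geq4$, so $x_3^4$ divides $\Phi$.

Fix a vertex $v$. For $w\neq v$, let $\delta_{wv}=\det(\lambda_w,\lambda_v,x_3)$. This is the third coordinate of $\lambda_w\times\lambda_v$, and it is nonzero by genericity. Parametrize the affine line $\{\lambda_v=0,\ x_3=1\}$ as
\[y(z)=y_0+z\,(\lambda_v\times x_3).\]
Then $\lambda_w(y(z))=\delta_{wv}(z-z_w)$, where $y(z_w)=(\lambda_w\times\lambda_v)/\delta_{wv}$. The terms of $\Phi$ with $v\notin g$ vanish on this line, so
\[\sum_{w:\,wv\in G}\frac{\omega_{wv}}{\delta_{wv}(z-z_w)}=\frac{\Phi(y(z))}{\prod_{w\neq v}\lambda_w(y(z))}.\]
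On the right, the numerator has degree at most $6$ in $z$ and the denominator has degree $11$. Expanding at infinity gives $\sum_w\omega_{wv}\delta_{wv}^{-1}z_w^i=0$ for $0\leq i\leq3$. Hence, for every cubic form $f$,
\[\sum_{w:\,wv\in G}\omega_{wv}\,\delta_{wv}^{-4}\,f(\lambda_w\times\lambda_v)=0.\]
Since $\delta_{wv}^4=\delta_{vw}^4$, the weighting $\omega_{wv}\delta_{wv}^{-4}$ is a cofactor stress of $K_{6,6}$. By Lemma \ref{lem:K66} it is zero, which contradicts $\Phi\neq0$.
\end{proof}

\end{document}
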